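\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{amsfonts,amssymb,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\B{\mathbb{B}}
\newcommand\Oscr{\mathscr{O}}
\newcommand\Kscr{\mathscr{K}}
\newcommand\Uscr{\mathscr{U}}
\newcommand\wt{\widetilde}

\title[Convex embeddings and Runge tubes]
{Holomorphically convex embeddings and Runge tubes in positive codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a holomorphic embedding of a neighbourhood of a compact
holomorphically convex set $K$ into an arbitrary Stein manifold of larger dimension
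can be approximated by embeddings which map $K$ onto a holomorphically convex set.
Consequently, in positive codimension the Anders\'en--Lempert theorem needs no convexity
hypothesis along the isotopy. We also obtain an existence theorem for nonproper embeddings
in every positive codimension into a large class of Stein manifolds with the density property,
and a topological characterization of the vector bundles whose total spaces are Runge domains
in such a manifold.
\end{abstract}

\keywords{Stein manifold, holomorphic hull, Runge domain, density property}
\subjclass[2020]{32E20, 32E30, 32H02, 32M17, 32Q40}

\maketitle

\section{Introduction}\label{sec:intro}

Which complex manifolds are domains in a Euclidean space, or in another manifold with
many automorphisms? The main tool for this question is approximation by automorphisms,
and it applies to holomorphically convex sets. Embeddings do not preserve convexity:
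Wermer \cite{Wermer} found an embedded polydisc whose image is not polynomially convex.
An inductive construction of embeddings therefore tends to destroy the hypothesis which
its next step requires. We show that in positive codimension an arbitrarily small perturbation
always restores it.

Throughout the paper, an {\em embedding} is an injective holomorphic immersion,
not necessarily proper.

\begin{theorem}\label{th:convex}
Let $X$ and $Y$ be Stein manifolds with $\dim X<\dim Y$, let $K\subset X$ be a compact
$\Oscr(X)$-convex set, and let $f$ be an embedding of a neighbourhood of $K$ into $Y$.
Then $f$ can be approximated, uniformly on a fixed neighbourhood of $K$, by embeddings $g$
such that $g(K)$ is $\Oscr(Y)$-convex.
\end{theorem}

Convexity of the image is an open condition (Lemma \ref{lem:stable}), so it is a generic one.
No flexibility of $Y$ is assumed. The dimension hypothesis is optimal. In Wermer's example a
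holomorphic disc has its boundary in the interior of the image without being contained in the
image, and this persists under small perturbations.

Generic polynomial convexity is known for totally real submanifolds of $\C^n$ of dimension
less than $n$; see Forstneri\v c and Rosay \cite{FR}, Forstneri\v c \cite{F1994}, and
L{\o}w and Wold \cite{LW}. For complex curves with boundary it follows from Stolzenberg's
description of hulls of real curves \cite{Stolzenberg}. These results do not cover a piece of
a complex hypersurface in $\C^n$ for $n\ge 3$, whose real dimension $2n-2$ exceeds $n$.

A Stein manifold has the {\em density property} if its complete holomorphic vector fields
generate a dense Lie subalgebra of all holomorphic vector fields (Varolin \cite{Varolin}).
Our first application holds for all such manifolds.

\begin{corollary}\label{cor:AL}
Let $X,Y,K$ be as in Theorem \ref{th:convex}, and assume that $Y$ has the density property.
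Let $f_t$, $t\in[0,1]$, be a continuous family of embeddings of a neighbourhood of $K$ into $Y$
such that $f_0(K)$ is $\Oscr(Y)$-convex. Then $f_1$ is a uniform limit on $K$ of maps
$\Theta\circ f_0$, where $\Theta$ is a holomorphic automorphism of $Y$.
\end{corollary}

We turn to the existence of embeddings. A Stein manifold of dimension $d\ge2$ embeds properly
in $\C^n$ for $n\ge [3d/2]+1$ by Eliashberg and Gromov \cite{EG} and Sch\"urmann \cite{Schurmann}.
It embeds properly, in every homotopy class, in any Stein manifold with the density property of
dimension $n\ge 2d+1$ by Andrist, Forstneri\v c, Ritter, and Wold \cite{AFRW}.
Forstneri\v c \cite[Theorems 1.1, 1.5 and 5.2]{F2022} found Euclidean neighbourhoods of Stein
submanifolds, and their analogues in manifolds with the density property, in these ranges of dimensions.
We remove the restriction on the codimension for the following targets.

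\begin{definition}\label{def:tube}
A {\em closed tube} in a Stein manifold $Y$ is an open subset biholomorphic to $U\times F$,
where $U$ is an open ball of positive dimension and $F$ is a connected Stein manifold of dimension
at least $2$ with the density property, such that $P\times F$ is closed in $Y$ for every compact set
$P\subset U$.
\end{definition}

\begin{theorem}\label{th:tubes}
Let $Y$ be a connected Stein manifold of dimension $n$ which has the density property and contains
a closed tube. Let $X$ be a Stein manifold of dimension $1\le d<n$, and let $N\to X$ be a holomorphic
vector bundle of rank $n-d$. Assume that $f_0:X\to Y$ is a continuous map such that
$f_0^*TY\cong TX\oplus N$ as topological complex vector bundles.
\begin{enumerate}[\rm (a)]
\item The map $f_0$ is homotopic to an embedding $f:X\to Y$ with normal bundle $N$ which maps
every compact $\Oscr(X)$-convex set onto an $\Oscr(Y)$-convex set.
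\item The total space of $N$ is biholomorphic to a Runge domain in $Y$.
\end{enumerate}
\end{theorem}

If $N$ is biholomorphic to a domain in $Y$, then its zero section provides such a map $f_0$.
Hence the theorem characterizes the vector bundles of positive rank which are Runge domains in $Y$.
For these manifolds it answers the main question of Gorai and Paul \cite{GP}, who asked for
conditions under which a Stein manifold is a Runge domain in a given Stein manifold with the
density property, and who treated among others the cylinders $(\C^d\setminus\{h=0\})\times\C$.

The theorem applies to $\C^n$ for $n\ge3$, and to $Y_0\times\C$ for every connected Stein manifold $Y_0$
with the density property \cite{Varolin}. It also applies to $SL_m(\C)$ for $m\ge2$ \cite{TV},
to the hypersurfaces $uv=p(z)$ of dimension at least $3$ with $p=0$ smooth and reduced \cite{KK},
and to the Koras--Russell cubic $x+x^2y+z^2+t^3=0$ \cite{Leuenberger}. In the hypersurfaces, a tube
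lies over any disc on which $u$, respectively $x$, does not vanish. The group $SL_2(\C)$ is one of these
hypersurfaces, and for $m\ge3$ one uses the cosets of a closed subgroup isomorphic to $\C^2$.

Together with the tubular neighbourhood theorem of Docquier and Grauert
\cite[Theorem 3.3.3]{F2017}, part (b) gives the following.

\begin{corollary}\label{cor:Euclid}
A Stein submanifold $M$ of positive codimension in a complex manifold $Z$ of dimension $n\ge3$
has a neighbourhood biholomorphic to a domain in $\C^n$ if and only if $TZ|_M$ is trivial.
\end{corollary}

In particular, Forster's surface $\mathbb{CP}^2\setminus\{x^2+y^2+z^2=0\}$, which has no proper
embedding in $\C^3$, has a nonproper one. This was left open in \cite[Example 2.5]{F2022}.

Our results fall short of a full solution of the embedding problem in several respects.
The embeddings need not be proper, and Forster's surface shows that they cannot always be made so.
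A closed tube forces $n\ge3$, so nothing is claimed about embedding open Riemann surfaces in $\C^2$.
We do not treat codimension zero, although the existence of equidimensional {\em immersions} of
parallelizable Stein manifolds has recently been established \cite{Imm}. The following also remains open.

\begin{problem}
Does Theorem \ref{th:tubes} hold for every Stein manifold of dimension at least $3$ with the density property?
\end{problem}

The proof of Theorem \ref{th:convex} (Section \ref{sec:proof-convex}) rests on Proposition
\ref{prop:hull}. We approximate $f$ by a proper map defined only on a slightly larger domain than $K$.
That domain carries a negative plurisubharmonic exhaustion function, and in positive codimension
the number of points in a fibre of a generic map is bounded in terms of the dimensions alone.
Summing the exhaustion function over the fibres then confines the hull to the part on which
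the map is an embedding.

Theorem \ref{th:tubes} (Section \ref{sec:proof-tubes}) needs one further ingredient, an extension
lemma which requires a convex image but does not produce one (Lemma \ref{lem:extension}).
We alternate it with Theorem \ref{th:convex}. The lemma uses fibrewise contractions to avoid a
convex set, an idea due to Kusakabe \cite{Kusakabe} and to Forstneri\v c and Wold \cite{FW2}.
The induction over bumps and handles follows Forstneri\v c \cite{F2003}, and the passage from (a) to (b)
is the argument of Forstneri\v c and Wold \cite{FW1}.

\section{Hulls of images of finite maps}\label{sec:hulls}

In this section we recall some consequences of the local maximum principle, and we prove
the estimate on which the paper is based. Recall that a compact $\Oscr(Y)$-convex set in a Stein
manifold $Y$ has a basis of Stein neighbourhoods which are Runge in $Y$.

\begin{lemma}\label{lem:Rossi}
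Let $H$ be the holomorphic hull of a compact set $A$ in a Stein manifold, and let $y\in H\setminus A$.
Assume that near $y$ the set $H$ lies in a complex submanifold $S$. Then no smooth strongly
plurisubharmonic function on $S$ has a local maximum on $H$ at $y$.
\end{lemma}

\begin{proof}
Such a function extends to a strongly plurisubharmonic function near $y$ in the ambient manifold.
If it has a local maximum on $H$ at $y$, the exponential of its Levi polynomial peaks locally on $H$ at $y$.
This contradicts Rossi's local maximum modulus principle \cite{Rossi}.
\end{proof}

In the next two lemmas, $X$ and $Y$ are Stein manifolds with $\dim X\le \dim Y$,
and $K\subset X$ is a compact $\Oscr(X)$-convex set.

\begin{lemma}\label{lem:inside}
Let $g$ be an embedding into $Y$ of a neighbourhood of a compact set $Q\supset K$.
If the $\Oscr(Y)$-hull $H$ of $g(K)$ lies in $g(Q)$, then $H=g(K)$.
\end{lemma}

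\begin{proof}
Suppose that $g(x_0)\in H$ for some $x_0\in Q\setminus K$. Choose a smooth strongly plurisubharmonic
function $\rho$ on $X$ with $\rho(x_0)>\max_K\rho$. Its maximum on $Q\cap g^{-1}(H)$ is attained at a point
$x_1\notin K$. Since $g|_Q$ is a homeomorphism onto its image, near $g(x_1)$ the set $H$ lies in the image
of a small neighbourhood of $x_1$. This contradicts Lemma \ref{lem:Rossi} for $\rho\circ g^{-1}$.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $f$ be an embedding of a neighbourhood of $K$ into $Y$ such that $f(K)$ is $\Oscr(Y)$-convex.
Then $g(K)$ is $\Oscr(Y)$-convex for every holomorphic map $g$ which is sufficiently close to $f$
on that neighbourhood.
\end{lemma}

\begin{proof}
Choose a compact neighbourhood $Q$ of $K$ in the domain of $f$, and a Runge Stein neighbourhood $\Omega$
of $f(K)$ whose closure misses $f(bQ)$. For $g$ close to $f$, the map $g$ is an embedding near $Q$, and
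$g(Q)\cap\Omega$ is a closed complex submanifold of $\Omega$ containing $g(K)$. The hull of $g(K)$ in $Y$
equals its hull in $\Omega$, so it lies in $g(Q)$. Apply Lemma \ref{lem:inside}.
\end{proof}

The point of the following estimate is that the level on the right hand side depends on the map
only through the number $r$.

\begin{proposition}\label{prop:hull}
Let $Z$ be a complex manifold of dimension $D$, and let $\psi<0$ be a smooth plurisubharmonic function on $Z$.
Let $G:Z\to\B$ be a proper holomorphic map to an open ball $\B\subset\C^m$ whose fibres have at most $r$ points.
Then, for every compact set $A\subset\{\psi\le-1\}$, the polynomial hull $H$ of $G(A)$ satisfies
\[
	H\subset G\bigl(\{\psi\le -r^{-D-1}\}\bigr).
\]
\end{proposition}

\begin{proof}
The image $S_0=G(Z)$ is a closed analytic subset of $\B$ of dimension at most $D$. There are closed analytic sets
\[
	S_0\supset S_1\supset\cdots\supset S_{D+1}=\varnothing
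\]
such that each $S_i\setminus S_{i+1}$ is a complex manifold over which the reduced set $G^{-1}(S_i)$ is an
unbranched finite covering. Indeed, let $S_{i+1}$ consist of the singular locus and the components of
nonmaximal dimension of $S_i$, the images of the corresponding parts of $G^{-1}(S_i)$, and the critical values of
$G:G^{-1}(S_i)\to S_i$. The dimension drops at each step.

Set $E_i=G(\{\psi\le-r^{-i}\})$. These are increasing closed subsets of $\B$ containing $G(A)$.
We prove by induction that
\begin{equation}\label{eq:induction}
	H\subset E_i\cup S_i,\qquad i=0,\ldots,D+1.
\end{equation}
The last case is the proposition. The case $i=0$ holds since $H$ is a compact subset of $\B$, and $S_0$ is
defined by holomorphic functions on $\B$, which are limits of polynomials.

Assume \eqref{eq:induction} for some $i\le D$, and suppose that there is a point
$y_0\in H\setminus(E_{i+1}\cup S_{i+1})$. Then $y_0\in S_i\setminus S_{i+1}$. On this manifold consider the
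smooth negative plurisubharmonic function
\[
	u(y)=\sum_{x\in G^{-1}(y)}\psi(x).
\]
At a point of $E_i$ one term is at most $-r^{-i}$ and all terms are negative, so $u\le -r^{-i}$ there.
At $y_0$ there are at most $r$ terms and each exceeds $-r^{-i-1}$, so $u(y_0)>-r^{-i}$.

Choose $h\in\Oscr(\B)$ which vanishes on $S_{i+1}$, with $h(y_0)\ne0$ and $|h|\le1$ on $H$. Put
\[
	w(y)=u(y)+\epsilon\bigl(\log|h(y)|+|y|^2\bigr),\qquad y\in S_i\setminus\{h=0\}.
\]
For small $\epsilon>0$, the value $w(y_0)$ exceeds the supremum of $w$ over $H\cap E_i\cap S_i\setminus\{h=0\}$.
As $w$ tends to $-\infty$ along $\{h=0\}$, it attains its maximum over $H\cap S_i\setminus\{h=0\}$ at a
point $y_1\notin E_i$. In particular $y_1\notin G(A)$. By \eqref{eq:induction}, near $y_1$ the set $H$ lies in the
manifold $S_i\setminus S_{i+1}$, on which $w$ is strongly plurisubharmonic. This contradicts Lemma \ref{lem:Rossi}.
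\end{proof}

\section{Proof of Theorem \ref{th:convex} and Corollary \ref{cor:AL}}\label{sec:proof-convex}

We use the theorem of Narasimhan \cite{Narasimhan} and Bishop \cite{Bishop} that, for a Stein manifold $Z$
and $m>\dim Z$, proper maps are dense among the holomorphic maps $Z\to\C^m$; see \cite[Section 2.4]{F2017}.

\begin{proof}[Proof of Theorem \ref{th:convex}]
After shrinking $X$ around $K$ we may assume that $f$ is an embedding of $X$. Let $K_1$ be a compact
$\Oscr(X)$-convex neighbourhood of $K$.

We first thicken $f$ to a map into a Euclidean space with the same codimension.
Realize $Y$ as a closed submanifold of $\C^m$, and choose a holomorphic subbundle $\nu\subset Y\times\C^m$
complementary to $TY$. Let $\wt X$ be the total space of $f^*\nu$, with $X$ as its zero section.
It is a Stein manifold of dimension $D=m-\dim Y+\dim X<m$. The map
\[
	\tilde f:\wt X\to\C^m,\qquad \tilde f(x,v)=f(x)+v,
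\]
is an embedding on a neighbourhood $\Omega$ of $K_1$ in $\wt X$. If $\Omega$ is small, then
$\Omega\cap \tilde f^{-1}(Y)=\Omega\cap X$, and $\tilde f$ is transverse to $Y$ along the fibres of $\wt X$.
Choose a smooth strongly plurisubharmonic exhaustion function $\psi$ on $\wt X$ with $\psi<-1$ on $K_1$ and
$\{\psi\le0\}\subset\Omega$. Set
\[
	Z_0=\{\psi<0\},\qquad A=\{\psi\le-1\},\qquad Q=\{\psi\le-m^{-D-1}\}.
\]
These sets are fixed before any approximation is made.

Approximate $\tilde f$ on a compact neighbourhood of $Q$ by a proper holomorphic map $G_0:Z_0\to\C^m$.
Choose an open ball $\B\supset G_0(Q)$ and a compact set $Q'\subset Z_0$ whose interior contains
$G_0^{-1}(\overline\B)$. For $m+1$ distinct points to have the same image is a condition of codimension $m^2$
on a manifold of dimension $D(m+1)<m^2$. Holomorphic functions on $Z_0$ take arbitrary values at finitely many
points, so by transversality a generic holomorphic map $G:Z_0\to\C^m$ has at most $m$ points in every fibre.
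Take such a $G$ close to $G_0$ on $Q'$. Then $G(bQ')\cap\overline\B=\varnothing$, so $G$ maps the open set
$Z=Q'\cap G^{-1}(\B)\supset Q$ properly to $\B$. By Proposition \ref{prop:hull},
\begin{equation}\label{eq:hullQ}
	\text{the polynomial hull of $G(A)$ lies in $G(Q)$.}
\end{equation}

It remains to intersect with $Y$. Fix a small compact neighbourhood $Q_1$ of $Q\cap X$ in $X$.
If $G$ is close enough to $\tilde f$ near $Q$, the implicit function theorem gives a small holomorphic section
$\sigma$ of $\wt X\to X$ near $Q_1$ such that
\[
	g(x):=G(x,\sigma(x))\in Y,
\]
and such that $Q\cap G^{-1}(Y)$ lies in the graph of $\sigma$ over $Q_1$. The map $g$ is as close to $f$ near
$Q_1\supset K_1$ as we wish, and hence is an embedding there. Moreover $g(K)\subset G(A)$.
By \eqref{eq:hullQ}, the $\Oscr(Y)$-hull of $g(K)$ lies in $G(Q)\cap Y\subset g(Q_1)$.
Lemma \ref{lem:inside} shows that $g(K)$ is $\Oscr(Y)$-convex.
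\end{proof}

We recall the theorem of Anders\'en and Lempert \cite{AL} and Forstneri\v c and Rosay \cite{FR}, extended to manifolds
by Varolin \cite{Varolin}, in the version with parameters of Kutzschebauch and Ramos-Peon \cite[Theorem 2.2]{KRP}.
A map between subsets of $U\times F$ is {\em fibred} if it preserves the projection to $U$.

\begin{theorem}\label{th:AL}
Let $U$ be a Stein manifold (possibly a point) and $F$ a Stein manifold with the density property.
Let $\Phi_t$, $t\in[0,1]$, be a smooth isotopy of fibred injective holomorphic maps from a neighbourhood of a
compact set $A\subset U\times F$ into $U\times F$, with $\Phi_0$ the inclusion. If every $\Phi_t(A)$ is
$\Oscr(U\times F)$-convex, then $\Phi_1$ is a uniform limit near $A$ of fibred automorphisms of $U\times F$.
\end{theorem}

\begin{proof}[Proof of Corollary \ref{cor:AL}]
Call a family $g_t$ {\em good} if $\tilde g(x,t)=(g_t(x),t)$ is an embedding of a neighbourhood of
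$K\times[0,1]\subset X\times\C$ into $Y\times\C$ which maps $K\times[0,1]$ onto a holomorphically convex set.
For a good family, the velocity $\partial_t g_t$ extends by Cartan's theorem to a holomorphic vector field, tangent to
the fibres of $Y\times\C\to\C$, near that set. Its flow is an isotopy of biholomorphic maps near $g_0(K)$ which takes
$g_0$ to $g_t$, and the sets $g_t(K)$ are $\Oscr(Y)$-convex. By Theorem \ref{th:AL}, $g_1$ is a uniform limit on $K$
of maps $\Theta\circ g_0$.

Realize $Y$ in $\C^m$, and let $\pi$ be a holomorphic retraction of a neighbourhood onto $Y$.
Polynomial approximation in $t$, followed by $\pi$, approximates $f_t$ by a family which is holomorphic in $t$ near $[0,1]$.
Apply Theorem \ref{th:convex} to the associated map into $Y\times\C$ and to a small compact holomorphically convex
neighbourhood of $K\times[0,1]$. By the implicit function theorem we can reparametrize the resulting embedding
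so that its last component is again $t$. By Lemma \ref{lem:inside} this gives a good family $g_t$ as close to $f_t$ as desired.

The family $\pi((1-t)f_0+tg_0)$ is close to the constant family $f_0$, so it is good by Lemma \ref{lem:stable}.
Choose an automorphism $\Theta_1$ with $\Theta_1\circ g_0$ close to $g_1$, and then an automorphism $\Theta_2$
with $\Theta_2\circ f_0$ so close to $g_0$ that $\Theta_1\circ\Theta_2\circ f_0$ is close to $g_1$, and hence to $f_1$, on $K$.
\end{proof}

\section{An extension lemma for biholomorphic maps}\label{sec:extension}

In this section $X$, $N$ and $Y$ are as in Theorem \ref{th:tubes}, and $d\ge2$. We identify $X$ with the zero
section of $N$. Let $T=U\times F\subset Y$ be a closed tube, and set
\[
	c=n-d,\qquad q=\dim F,\qquad \ell=\max\{1,q-c\}.
\]
Since $2\le q\le n-1$, we have $1\le\ell\le d-1$ and $0\le q-\ell\le c$.

\begin{definition}\label{def:bump}
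A pair $K\subset K'$ of compact $\Oscr(X)$-convex sets is a {\em special bump} if there are a Runge domain
$\Uscr\subset X$, holomorphic coordinates $z=(z',z'')\in\C^{d-\ell}\times\C^\ell$ in which $\Uscr$ is convex, and
closed balls $V_0\Subset V\subset\C^{d-\ell}$ and $W\subset\C^\ell$ centred at the origin, with
$V\times W\subset\Uscr$, such that
\begin{enumerate}[\rm (i)]
\item $K\cap\Uscr$ and $K'\cap\Uscr$ are convex,
\item $V\times\{0\}\subset K$ and $K'\cap(V\times bW)=\varnothing$, and
\item $K'\setminus K\subset V_0\times W$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:chain}
Let $\rho$ be a smooth strongly plurisubharmonic function on a Runge Stein open subset of $X$.
If $\{\rho\le b\}$ is compact and $\rho$ has no critical values in $[a,b]$, then $\{\rho\le b\}$ is obtained from
$\{\rho\le a\}$ by finitely many special bumps.
\end{lemma}

\begin{proof}
Fix $s_0\in[a,b]$ and a point $p$ with $\rho(p)=s_0$. Since $d\rho_p\ne0$, there are holomorphic coordinates near $p$
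in which $\rho$ is strongly convex. Let $\Uscr$ be a small Runge coordinate ball about $p$. On an $\ell$-dimensional
complex affine plane through $p$ tangent to $\{\rho=s_0\}$, the function $\rho$ has a strict minimum at $p$.
Tilt the plane slightly about $p$. The tilted plane contains a point $o$ near $p$ with $\rho(o)<s_0$, and a ball $W$
centred at $o$, with $p$ in its interior, on whose boundary $\rho>s_0$. Take affine coordinates in which $o$ is the origin and
the plane is $\{z'=0\}$. For a small ball $V$ we have $\rho<s_0$ on $V\times\{0\}$ and $\rho>s_0$ on $V\times bW$.
Let $V_0$ be a smaller concentric ball. These inequalities and strong convexity persist under small
$\mathscr C^2$ perturbations of $\rho$.

Cover $\{\rho=s_0\}$ by the interiors of finitely many such sets $V_0\times W$. Choose smooth functions $\chi_j\ge0$
supported in them, whose sum is at most $1$ and equals $1$ near $\{\rho=s_0\}$. For $s<t$ close to $s_0$, the sets
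\[
	\bigl\{\rho\le s+(t-s)(\chi_1+\cdots+\chi_j)\bigr\}
\]
are compact sublevel sets of plurisubharmonic functions, hence $\Oscr(X)$-convex, and they form a chain of special bumps
from $\{\rho\le s\}$ to $\{\rho\le t\}$. The lemma follows from compactness of $[a,b]$.
\end{proof}

We shall use two standard facts. The first is a consequence of Theorem \ref{th:AL}.
\begin{enumerate}[\rm (A)]
\item If $\phi$ and $\chi$ are biholomorphic maps into $Y$ near a compact convex set $C\subset\C^n$, and
$\phi(C)$ and $\chi(C)$ are $\Oscr(Y)$-convex, then $\chi$ is a uniform limit near $C$ of maps $\Theta\circ\phi$
with $\Theta$ an automorphism of $Y$.
\end{enumerate}
The required isotopy contracts $C$ towards one of its points, and joins the two $1$-jets at this point in the connected
frame bundle of $Y$. The second fact is Forstneri\v c's splitting lemma \cite[Theorem 9.7.1]{F2017}.
\begin{enumerate}[\rm (A)]
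\item[\rm (B)] Let $A,B$ be compact sets in a complex manifold such that $A\cup B$ and $A\cap B$ are Stein compacts and
$\overline{A\setminus B}\cap\overline{B\setminus A}=\varnothing$. Given a neighbourhood $\wt C$ of $A\cap B$, there are
neighbourhoods $A'\supset A$ and $B'\supset B$ such that every biholomorphic map $\gamma$ sufficiently close to the identity on
$\wt C$ satisfies $\gamma\circ\alpha=\beta$ on $A'\cap B'$. Here $\alpha$ and $\beta$ are biholomorphic on $A'$ and $B'$,
respectively, and they tend to the identity as $\gamma$ does.
\end{enumerate}

\begin{lemma}\label{lem:extension}
Let $K\subset K'$ be a special bump. Let $\phi$ be a biholomorphic map from a neighbourhood of $K$ in $N$ into $Y$
such that $\phi(K)$ is $\Oscr(Y)$-convex. Then $\phi$ can be approximated, uniformly on a neighbourhood of $K$ in $N$,
by biholomorphic maps from neighbourhoods of $K'$ in $N$ into $Y$.
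\end{lemma}

\begin{proof}
{\em Step 1: choice of sets.}
Trivialize $N$ over $\Uscr$, with fibre coordinates $y=(y',y'')$ where $y''\in\C^{q-\ell}$. Write
\[
	u=(z',y')\in\C^{n-q},\qquad w=(z'',y'')\in\C^q,\qquad Z=N|_{V\times W}.
\]
Choose concentric balls $V_0\Subset V_1\Subset V_2\Subset V$, and set $B=K'\cap(V_1\times W)$.
Then $K\cup B=K'$, the set $C=K\cap B$ is convex, and the pair $(K,B)$ in $N$ satisfies the hypotheses of (B).

Shrink the domain $\Omega$ of $\phi$ so that $\phi(\Omega)$ is Stein and Runge in $Y$. Then $\phi$ maps every compact
$\Oscr(N)$-convex subset of $\Omega$ onto an $\Oscr(Y)$-convex set. We make the following choices, in this order.
\begin{itemize}
\item $C_2\subset\Omega\cap N|_\Uscr$ is a compact convex neighbourhood in $N$ of $K\cap Z$.
\item $\Kscr\subset\Omega$ is a compact $\Oscr(N)$-convex neighbourhood of $K$ in $N$ such that $\Kscr\cap Z$ lies in the
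interior of $C_2$ and $\Kscr$ has no points over $V\times bW$.
\item $C'$ is a compact convex neighbourhood in $N$ of $K\cap Z$, contained in the interior of $\Kscr$.
\item For a small $r>0$ we set
\[
	P=V_2\times\{|y'|\le r\},\qquad Z_P=\{(u,w):u\in P,\ z''\in W,\ |y''|\le r\},
\]
and $C_1=C'\cap Z_P$.
\end{itemize}
By (ii), if $r$ is small then $C_1$ is a neighbourhood of $P\times\{0\}$ relative to $Z_P$. It is convex, it lies in the
interior of $\Kscr\cap Z$, and its interior contains $C$. The interior of $Z_P$ contains $B$. Fix a neighbourhood $\wt C$
of $C$ with closure in the interior of $C_1$.

Choose local coordinates on $F$ and a product of small closed balls in $T=U\times F$ which is $\Oscr(Y)$-convex.
By a dilation and a translation we identify a neighbourhood of $C_2\cup Z_P$ with a subset of this product, so that $u$ is the
coordinate on $U$ and $w$ is a local coordinate on $F$. Under this identification, compact convex subsets of
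$C_2\cup Z_P$ are $\Oscr(Y)$-convex. All these choices are now fixed.

\smallskip
{\em Step 2: straightening $\phi$ near the bump.}
By (A) there is an automorphism $\Theta$ of $Y$ such that $\phi_1=\Theta\circ\phi$ is as close as desired to the identity
near $C_2$. The set $\phi_1(\Kscr)$ is $\Oscr(Y)$-convex. Since $P\times F$ is closed in $Y$, the intersection
$\phi_1(\Kscr)\cap(P\times F)$ is compact, and it is $\Oscr(T)$-convex. It is the disjoint union of
\[
	L=\phi_1(\Kscr\cap Z)\cap(P\times F)\quad\text{and}\quad R=\phi_1(\Kscr\setminus Z)\cap(P\times F).
\]
Both sets are compact. For $R$, note that a limit point of $\Kscr\setminus Z$ in $Z$ lies in $C_2$ and has $z'\in bV$,
so $\phi_1$ maps it outside $P\times F$. Since $\phi_1$ is close to the identity on $C_2$, we also have $C_1\subset L$.

\smallskip
{\em Step 3: moving the bump away from $R$.}
Let $\delta_t(u,w)=(u,tw)$ for $0<t\le1$. Then $\delta_t(C_1)\subset C_1$, and we can fix $\lambda>0$ with
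$\delta_\lambda(Z_P)\subset C_1$. The set $R\cup\delta_t(C_1)$ is $\Oscr(T)$-convex for each $t$. Indeed, its hull lies
in $R\cup L$, the two parts of which are separated by a function in $\Oscr(T)$, and $\delta_t(C_1)\subset L$ is $\Oscr(T)$-convex.

Apply Theorem \ref{th:AL} to the fibred isotopy which is the identity near $R$ and equals $\delta_t$, $t\in[\lambda,1]$,
near $C_1$. We obtain a fibred automorphism $\Lambda$ of $T$ which is close to the identity on $R$ and close to
$\delta_\lambda$ on $C_1$. Put
\[
	\Psi=\Lambda^{-1}\circ\delta_\lambda:Z_P\to P\times F .
\]
This map is injective, it preserves $u$, and it is as close as desired to the identity near the closure of $\wt C$.
As $\Lambda(R)$ is close to $R$, it misses $C_1\supset\delta_\lambda(Z_P)$. Therefore
\begin{equation}\label{eq:avoid}
	\Psi(Z_P)\cap R=\varnothing .
\end{equation}

\smallskip
{\em Step 4: gluing.}
The map $\gamma=\Psi^{-1}\circ\phi_1$ is as close as desired to the identity on $\wt C$. By (B) there are
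biholomorphic maps $\alpha$ near $K$ and $\beta$ near $B$, close to the identity, such that
$\phi_1\circ\alpha=\Psi\circ\beta$ near $C$. We may assume that $\alpha(K)\subset\Kscr$ and $\beta(B)\subset Z_P$.
The two sides define a locally biholomorphic map $\phi_2$ near $K'$, which is injective on $K$ and on $B$.

Suppose that $\phi_1(\alpha(a))=\Psi(\beta(b))$ for some $a\in K\setminus B$ and $b\in B\setminus K$.
By \eqref{eq:avoid} this point belongs to $L$, so $\alpha(a)\in\Kscr\cap Z\subset C_2$. The maps $\alpha$, $\beta$ and
$\phi_1|_{C_2}$ are close to the identity and $\Psi$ preserves $z'$. Hence $z'(a)$ is close to $z'(b)$, which lies in
$V_0$ by (iii). Thus $z'(a)\in V_1$. Also $z''(a)\in W$, since $\Kscr\cap Z$ stays away from $V\times bW$.
This gives $a\in B$, a contradiction.

So $\phi_2$ is injective on $K'$, and hence on a neighbourhood of $K'$. The map $\Theta^{-1}\circ\phi_2$ equals
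$\phi\circ\alpha$ near $K$, so it approximates $\phi$ there.
\end{proof}

\section{Proof of Theorem \ref{th:tubes}}\label{sec:proof-tubes}

If $d=1$ then $n\ge2d+1$, so $f_0$ is homotopic to a proper embedding by \cite{AFRW}. As holomorphic vector bundles on
open Riemann surfaces are trivial, this proves (a). In the proof of (a) we may thus assume that $d\ge2$.

A {\em formal solution} is a pair $(f,\theta)$, where $f:X\to Y$ is continuous and $\theta:TN|_X\to f^*TY$ is a
continuous isomorphism of complex vector bundles. Since $TN|_X\cong TX\oplus N$, the hypothesis provides a formal solution
$(f_0,\theta_0)$. We say that $(f,\theta)$ is {\em holomorphic on} a compact set $K\subset X$ if it agrees near $K$ with
$(\phi,d\phi)|_X$ for a biholomorphic map $\phi$ from a neighbourhood of $K$ in $N$ into $Y$.

If $K$ is $\Oscr(X)$-convex, then an arbitrarily small perturbation of $\phi$ makes $\phi(K)$ an $\Oscr(Y)$-convex set.
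To see this, let $g$ be an approximation of $\phi|_X$ given by Theorem \ref{th:convex}, and write
$\phi^{-1}(g(x))=(b(x),s(x))$ with $s(x)\in N_{b(x)}$. Realize $N$ as a direct summand of a trivial bundle,
with holomorphic projections $\Pi_x$ onto $N_x$. Then
\[
	(x,v)\longmapsto \phi\bigl(b(x),\,s(x)+\Pi_{b(x)}v\bigr)
\]
is close to $\phi$ near $K$ and restricts to $g$ on $X$.

Choose a strongly plurisubharmonic Morse exhaustion function $\rho$ on $X$, with distinct critical values and in quadratic
normal form near its critical points \cite[Section 3.10]{F2017}. Write $K_a=\{\rho\le a\}$. We claim that for regular values
$a<b$, a formal solution which is holomorphic on $K_a$ is homotopic to one which is holomorphic on $K_b$,
by a homotopy which is as small as desired on $K_a$. There are two cases to consider.

\smallskip
{\em The noncritical case.} Suppose that $\rho$ has no critical values in $[a,b]$. Decompose the extension
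$K_a\subset K_b$ into special bumps by Lemma \ref{lem:chain}. At each bump, first perturb $\phi$ so that the current compact
set has $\Oscr(Y)$-convex image, and then apply Lemma \ref{lem:extension}. This gives a biholomorphic map near $K_b$ which approximates
$\phi$ near $K_a$. Since $K_a$ is a deformation retract of $K_b$, its $1$-jet is homotopic to $(f,\theta)$ over $K_b$, and the
homotopy extends to $X$. The argument applies to any function as in Lemma \ref{lem:chain}.

\smallskip
{\em The critical case.} Let $0$ be a critical value of $\rho$, with Morse index $k\le d$. We use
\cite[Lemma 3.11.1]{F2017}. For every small $\epsilon>0$ it provides a number $t\in(0,\epsilon)$, a totally real $k$-disc
$E$ attached to $K_{-\epsilon}$, and a strongly plurisubharmonic function $\tau$ on $\{\rho<3\epsilon\}$ without positive
critical values, such that
\[
	K_{-\epsilon}\cup E\subset\{\tau\le0\}\subset K_{-t}\cup E,\qquad
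	K_\epsilon\subset\{\tau\le2\epsilon\}\Subset\{\rho<3\epsilon\}.
\]
By the noncritical case we may assume that the formal solution is holomorphic on $K=K_{-t}$. It suffices to make it holomorphic
on $K\cup E$. It is then holomorphic on $\{\tau\le s\}$ for small $s>0$, and the noncritical case for $\tau$ reaches
$K_\epsilon$.

We deform $(f,\theta)$ over $E$, keeping it fixed near $K$. The compact manifold $f(K)$ can be shrunk within itself
to a small neighbourhood of a complex of real dimension at most $d$. Since $k+d<2n$, general position followed by an ambient isotopy gives
$f(E\setminus K)\cap f(K)=\varnothing$. Next, $\theta$ is injective on $TE\otimes\C\subset TN|_E$. By Gromov's
relative and $\mathscr C^0$-dense h-principle for totally real immersions \cite[Section 2.4]{Gromov}, we can arrange that $f|_E$ is a totally
real immersion with $d(f|_E)=\theta|_{TE}$, still avoiding $f(K)$. As $2k<2n$, a generic such map is injective on $K\cup E$.

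Now $(f,\theta)$ along $E$ is the $1$-jet of a smooth map on $N$ which equals $\phi$ near $K$ and whose differential is complex linear along $E$.
By Mergelyan's theorem on handlebodies (\cite[Section 3.8]{F2017}, \cite{FFW}), it can be approximated near $K$, and in the $1$-jet along
$E$, by a holomorphic map from a neighbourhood of $K\cup E$ in $N$ to $Y$. A close approximation is biholomorphic near $K\cup E$.
This proves the claim.

\smallskip
{\em Proof of} (a). Choose regular values $a_1<a_2<\cdots$ tending to $+\infty$ with $K_{a_1}=\varnothing$.
The claim gives successively homotopic formal solutions $(f_j,\theta_j)$, holomorphic on $K_{a_j}$, such that $f_j(K_{a_j})$ is
$\Oscr(Y)$-convex. By Lemma \ref{lem:inside}, so is $f_j(K_{a_{j-1}})$. If the approximations are close enough, the sequence and the
homotopies converge. The limit $f$ is an embedding homotopic to $f_0$, and $\theta=\lim\theta_j$ is a holomorphic isomorphism
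extending $df$. Hence the normal bundle of $f$ is isomorphic to $N$. By Lemma \ref{lem:stable} we can also ensure that every $f(K_{a_j})$ is
$\Oscr(Y)$-convex. Lemma \ref{lem:inside} then gives the same for every compact $\Oscr(X)$-convex set.

\smallskip
{\em Proof of} (b). We repeat the argument of \cite{FW1}, since $f$ need not be a homeomorphism onto its image.
By the Docquier--Grauert theorem, $f$ extends to a locally biholomorphic map $\phi$ on a neighbourhood of $X$ in $N$.
Put $\phi_\epsilon(x,v)=\phi(x,\epsilon v)$. Exhaust $N$ by compact $\Oscr(N)$-convex sets $D_j$, each contained in the interior
of the next. By (a), every compact $\Oscr(X)$-convex set has a neighbourhood in $N$ which $\phi$ maps biholomorphically onto a
Runge Stein domain. Hence there is a decreasing sequence $\epsilon_j>0$ such that, for $0<\epsilon\le\epsilon_j$, the map
$\phi_\epsilon$ is biholomorphic near $D_j$ and $\phi_\epsilon(D_j)$ is $\Oscr(Y)$-convex.

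Apply Theorem \ref{th:AL} to the isotopy $\phi_\epsilon\circ\phi_{\epsilon_{j+1}}^{-1}$ on $\phi_{\epsilon_{j+1}}(D_j)$, with
$\epsilon_{j+1}\le\epsilon\le\epsilon_j$. Inductively we find automorphisms $\Theta_j$ of $Y$ such that
$\Theta_{j+1}\circ\phi_{\epsilon_{j+1}}$ is as close as desired to $\Theta_j\circ\phi_{\epsilon_j}$ on $D_j$.
For close enough approximations, these maps converge to a biholomorphic map $\Phi:N\to\Phi(N)\subset Y$, and every
$\Phi(D_j)$ is $\Oscr(Y)$-convex by Lemmas \ref{lem:inside} and \ref{lem:stable}.
By the Oka--Weil theorem, $\Phi(N)$ is a Runge domain in $Y$. \qed

\end{document}
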